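\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=30mm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cX}{\mathcal X}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cA}{\mathcal A}
\newcommand{\cN}{\mathcal N}
\newcommand{\dt}{\partial_t}
\newcommand{\eps}{\varepsilon}
\newcommand{\dl}{\delta}
\newcommand{\les}{\lesssim}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\wick}[1]{\mathopen{:}#1\mathclose{:}}

\begin{document}

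\title[3-$d$ stochastic viscous NLW]{Global well-posedness and coming down from infinity for the three-dimensional stochastic viscous nonlinear wave equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Wick renormalized defocusing viscous nonlinear wave equation on the three-dimensional torus, forced by additive space-time white noise. We prove pathwise global well-posedness for every odd power $p\ge3$, including all the energy-supercritical ones. For $p\ge7$, solutions obey a bound of order $t^{-2/(p-5)}$ that does not depend on the initial data. This effect is due to the noise: the unforced equation has undamped oscillations of every amplitude. As a consequence, for $p\geq 7$ the dynamics has a unique invariant measure and mixes exponentially fast, uniformly in the initial data.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

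\subsection{Viscous nonlinear wave equations}

We study the stochastic viscous nonlinear wave equation (SvNLW) on $\T^3=(\R/\Z)^3$:
\begin{equation}\label{SvNLW}
\begin{cases}
\dt^2u+(1-\Delta)u+D\dt u+\wick{u^p}=\xi\\
(u,\dt u)|_{t=0}=(u_0,u_1).
\end{cases}
\end{equation}
Here $D=\sqrt{-\Delta}$, $p\ge3$ is an odd integer, $\xi$ is a space-time white noise on $\R\times\T^3$, and $\wick{u^p}$ is a Wick power.

The viscous wave equation was derived by Kuan and \v Cani\'c \cite{KC1} as a model of fluid-structure interaction; see \cite{KC2,KOC} for random forcing and random data. On $\T^2$, with the forcing $D^\alpha\xi$, Liu \cite{Liu} proved pathwise global well-posedness for $\alpha<\min(\frac12,\frac2{p-1}-\frac12)$. His proof is a Gronwall argument for the energy, and it requires almost one derivative on the stochastic convolution when $p$ is large. For $\alpha=\frac12$, where solutions are distributions, Liu and Oh \cite{LO} obtained pathwise global well-posedness when $p=3$. For higher powers they used an invariant Gibbs measure and random initial data. The results of Gubinelli, Koch, Oh, and Tolomeo \cite{GKOT} on the two-dimensional equation without viscosity are divided in the same way.

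Equation \eqref{SvNLW} combines three difficulties. First, its solutions are distributions, exactly as rough as those in \cite{LO,GKOT}. Second, the forcing and the damping do not satisfy the fluctuation-dissipation relation, so no Gibbs measure is available. Third, the equation is energy-supercritical for $p>5$. The published large data theory for the deterministic viscous equation in three dimensions, due to Savostianov and Zelik \cite{SZ}, stops at $p=5$. Without viscosity, defocusing supercritical wave equations can blow up in higher dimensions \cite{CIP,SWZ}.

\subsection{SvNLW with space-time white noise}

Let $L=\dt^2+D\dt-\Delta$. Its propagator is
\[
S(t)=e^{-\frac t2D}\,\frac{\sin(\frac{\sqrt3}2tD)}{\frac{\sqrt3}2D}.
\]
Fix a smooth $\chi:[0,\infty)\to[0,1]$ equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. For $t\geq0$, put
\[
G=\chi S,\qquad J=-(2\chi'\dt S+\chi''S+\chi'DS),
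\]
and extend both by zero to $t<0$. With $*$ denoting convolution in time, we have
\begin{equation}\label{param}
f=G*Lf+J*f.
\end{equation}
We use the stationary stochastic convolution $\Psi=G*\xi$, which solves $L\Psi=\xi-J*\xi$.

Let $\pi_n$ be the projection onto frequencies of size at most $n$, let $\sigma_n=\E[(\pi_n\Psi)^2]\sim\log n$, and let $H_j(\,\cdot\,;\sigma)$ be the Hermite polynomial of degree $j$ with variance $\sigma$. Equation \eqref{SvNLW} stands for the limit of
\begin{equation}\label{reg}
(L+1)u^{(n)}+H_p(u^{(n)};\sigma_n)=\pi_n\xi .
\end{equation}
Following \cite{DPD}, we set $\wick{\Psi^j}=\lim_nH_j(\pi_n\Psi;\sigma_n)$ and call $u=\Psi+v$ a solution if
\begin{equation}\label{veq}
Lv+\cN(v)=0,\qquad \cN(v):=\sum_{j=0}^p\binom pj\wick{\Psi^j}\,v^{p-j}+v+\Psi-J*\xi .
\end{equation}

Throughout, $\dl=\frac1{10p}$ and $\cC^a=B^a_{\infty,\infty}$. The phase space $\cX$ is the closure of the smooth pairs in $\cC^{-\dl}(\T^3)\times\cC^{-1-\dl}(\T^3)$. It contains $H^s\times H^{s-1}$ for $s\ge\frac32-\dl$.

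\begin{theorem}\label{THM:GWP}
Let $p\ge3$ be odd. Then \eqref{SvNLW} is pathwise globally well-posed in $\cX$. More precisely, there is an event of probability one on which, for every $(u_0,u_1)\in\cX$, there is a unique global solution $u=\Psi+v$ such that $v\in C((0,\infty);\cC^{2\dl})$ and $t^{3\dl}\|v(t)\|_{\cC^{2\dl}}$ is bounded near $t=0$. The pair $(u,\dt u)\in C(\R_+;\cX)$ depends continuously on the data. On bounded time intervals, it is the limit in probability of the solutions to \eqref{reg} with the same data.
\end{theorem}

In the supercritical range, much more is true.

\begin{theorem}\label{THM:CDI}
Let $p\ge7$ be odd. There are a constant $C$ and identically distributed random variables $K_{t_0}$, $t_0\ge0$, with all moments finite, such that the following holds for each $t_0$. Almost surely, for all initial data in $\cX$,
\begin{equation}\label{CDI}
\|u(t)-\Psi(t)\|_{L^\infty}\le C(t-t_0)^{-\frac2{p-5}}+K_{t_0},\qquad t_0<t\le t_0+1.
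\end{equation}
\end{theorem}

\begin{theorem}\label{THM:MIX}
Let $p\ge7$ be odd, and let $\mathsf P_t$ be the transition kernel of \eqref{SvNLW} on $\cX$. There is a unique invariant probability measure $\mu$, and for some $C,c>0$,
\[
\sup_{\mathsf x\in\cX}\|\mathsf P_t(\mathsf x,\cdot)-\mu\|_{\rm TV}\le Ce^{-ct}.
\]
\end{theorem}

Bounds independent of the data are known for parabolic equations \cite{MW,TW}, where they reflect the behavior of the ODE $a'=-a^p$. The mechanism here is different. The viscosity does not act on constants, so every solution of $a''+a+a^p=0$ solves the unforced equation. Hence \eqref{CDI} is false without the noise.

Let us describe the proof. Suppose that $v$ reaches a large amplitude $A$. We divide by $A$ and magnify space-time by $N=A^{(p-1)/2}$. This gives a bounded solution of the same equation with noise of size $A^{-1}$, which we study on three ranges of scales.

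\begin{itemize}
\item[(a)] On scales of order $A^2$, the solution is locally a spatially constant oscillation plus small Gaussian fluctuations. The work done by the noise is of the same order as the viscous dissipation. An entropy inequality shows that the dissipation is strictly larger. Hence the mean energy density decays in a time of order $A^2$, which is $A^{-(p-5)/2}$ in the original variables.
\item[(b)] On scales between $1$ and $A^2$, a modified energy density is a subsolution for $\dt+\frac12D$, up to errors that are summable over dyadic scales. This transfers the smallness to bounded scales.
\item[(c)] On bounded scales the noise disappears. We conclude by a Liouville theorem for the deterministic supercritical equation.
\end{itemize}

\begin{remark}
Several tools are taken from earlier work. The multiplier $Du$ and the factorization of $L$ appear in \cite{SZ}, and the pointwise convexity inequality for $D$ is that of \cite{CC}. The reduction of a universal bound to a Liouville theorem by doubling follows \cite{PQS}. The stationary limit in (a) is modeled on the theory of hydrodynamic limits \cite{GPV}, and the entropy inequality is a form of the second law of thermodynamics. For weighted inequalities for fractional Laplacians and their study by the Mellin transform, see \cite{Eil,Yaf}. The passage from Theorem \ref{THM:CDI} to Theorem \ref{THM:MIX} follows the scheme of \cite{TW}, with a delayed Girsanov shift in the spirit of \cite{MRS}.
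\end{remark}

\begin{remark}
The constants in Theorems \ref{THM:CDI} and \ref{THM:MIX} come from compactness and are not explicit. We do not prove that the exponent in \eqref{CDI} is optimal, and we make no claim about long-time behavior for $p=3,5$. The coefficient of $D\dt u$ is the one used in \cite{Liu,LO}. Its size matters in Lemmas \ref{LEM:Hardy} and \ref{LEM:osc}\,(i).
\end{remark}

\section{Preliminary lemmas}

Periodic functions are regarded as functions on $\R^3$. We write $z=(t,x)$, $B_R=B(0,R)$, and $d_yg=g(\cdot+y)-g$ for $y\in\R^3$.

\subsection{Function spaces and linear estimates}

We use two standard facts \cite{BCD}. Multiplication is bounded from $\cC^a\times\cC^b$ to $\cC^a$ if $a\le b$ and $a+b>0$. Moreover,
\begin{equation}\label{dual}
\Big|\int\phi f\Big|\les\|\phi\|_{L^1}^{1-\dl}\|\phi\|_{W^{1,1}}^{\dl}\|f\|_{\cC^{-\dl}} .
\end{equation}

For $\operatorname{Re}\tau>0$, the kernel of $e^{-\tau D}$ is $\pi^{-2}\tau(\tau^2+|x|^2)^{-2}$. The kernel of $S(t)$ is $\frac{t^2}{2\pi^2}(|x|^4-t^2|x|^2+t^4)^{-1}$. Thus $t^{-1}S$, $\dt S$, and $DS$ have kernels $t^{-3}k(x/t)$, where $k$ and all its derivatives are integrable. This gives the Schauder estimate
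\begin{equation}\label{Sch}
t^{-1}\|S(t)f\|_{\cC^b}+\|\dt S(t)f\|_{\cC^b}+\|S(t)f\|_{\cC^{b+1}}\les t^{a-b}\|f\|_{\cC^a}
\end{equation}
for $a\le b$ and $0<t\le1$. We put $P(s)=e^{-sD/2}$. Its kernel $P_s$ is a probability density with $P_s(x)\sim s(s+|x|)^{-4}$ and $|\nabla P_s|\les P_s/s$.

We have $Dg=-\pi^{-2}\,{\rm p.v.}\!\int d_yg\,|y|^{-4}dy$. Define
\[
\cQ(f,g)=\frac1{2\pi^2}\int_{\R^3}\frac{d_yf\,d_yg}{|y|^4}\,dy,\qquad\cQ(g)=\cQ(g,g).
\]
Then
\begin{equation}\label{carre}
gDg=\tfrac12D(g^2)+\cQ(g),\qquad\int fDg=\int\cQ(f,g),\qquad \|\cQ(g)\|_{L^\infty}\les\|g\|_{\cC^{3/4}}^2,
\end{equation}
where $f$ is assumed to decay in the second identity.

Let $\chi_R(x)=\chi(|x|/R)$. Then
\begin{align}
\|[D,\chi_R]g\|_{L^2(B_R)}&\les R^{-1}\sup_x\|g\|_{L^2(B(x,R))},\label{comm}\\
\|Dg\|_{L^2(B_{R/2})}&\les\|\nabla g\|_{L^2(B_R)}+R^{-1}\sup_x\|g\|_{L^2(B(x,R))}.\label{Riesz}
\end{align}
Indeed, we may take $R=1$ by scaling. The commutator is bounded on $L^2$ because $\big||\eta|-|\eta'|\big|\le|\eta-\eta'|$, and the part of $g$ outside $B_2$ is handled by the decay of $|y|^{-4}$. This proves \eqref{comm}, and \eqref{Riesz} follows from $\|D(\chi_Rg)\|_{L^2}=\|\nabla(\chi_Rg)\|_{L^2}$.

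\begin{lemma}\label{LEM:Hardy}
There is $c>0$ such that, for all $g\in H^1(\R^3;\mathbb C)$,
\[
\operatorname{Re}\Big(e^{-\frac{i\pi}3}\int\frac{\bar g\,Dg}{|x|}\,dx\Big)\ge c\int\frac{|g|^2}{|x|^2}\,dx .
\]
\end{lemma}

\begin{proof}
By Hardy's inequality and density, we may assume $g\in C_c^\infty$. Let $Y$ be a spherical harmonic of degree $\ell$. For $0<\operatorname{Re}s<3$, the unitary Fourier transform of $|x|^{-s}Y$ is
\[
i^{-\ell}2^{\frac32-s}\,\frac{\Gamma(\frac{\ell+3-s}2)}{\Gamma(\frac{\ell+s}2)}\,|\eta|^{s-3}Y;
\]
see \cite[Ch.~IV, Theorem 4.1]{SW}. Apply this to $s=\frac32+i\tau$ and to $s+1$. We get $D(|x|^{-s}Y)=M_\ell(\tau)|x|^{-s-1}Y$, where
\[
M_\ell(\tau)=2\mathsf R(q+\tfrac12)\overline{\mathsf R(q)},\qquad \mathsf R(q)=\frac{\Gamma(q+\frac12)}{\Gamma(q)},\qquad q=\frac\ell2+\frac14+\frac{i\tau}2 .
\]
Expand $|x|^{1/2}g$ and $|x|^{3/2}Dg$ in spherical harmonics and take the Fourier transform in $\log|x|$. By the identity above, the coefficients of the second function are those of the first multiplied by $M_\ell(\tau)$. By Plancherel's theorem, it suffices to prove $\inf|M_\ell|>0$ and $\sup|\arg M_\ell|<\frac\pi6$.

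Since $\mathsf R(q)\mathsf R(q+\frac12)=q$, we have $|M_\ell|=2|q|\ge\frac12$. By symmetry, let $q=a+ib$ with $b>0$. We have $(\log \mathsf R)'(q)=\sum_{k\ge0}(-1)^k(q+\frac k2)^{-1}$. The imaginary part is an alternating series, so $0<-\operatorname{Im}(\log\mathsf R)'(q)<b/(a^2+b^2)$. Integrating from $q$ to $q+\frac12$ gives
\[
|\arg M_\ell|<\arctan\frac ba-\arctan\frac b{a+\frac12}\le\arcsin\frac1{4a+1}\le\frac\pi6 .
\]
The argument vanishes at $b=0$ and tends to zero as $|q|\to\infty$. Hence its supremum is strictly less than $\frac\pi6$.
\end{proof}

\subsection{On the stochastic terms}

For an integer $A\ge2$, put
\[
\eps=A^{-1},\qquad N=A^{\frac{p-1}2}\geq A,\qquad\xi_A(z)=N^{-2}\xi(z/N).
\]
Then $\xi_A$ is a white noise on $\R\times(\R/N\Z)^3$. Suppressing $A$ from the notation, we define
\[
\psi=G*\xi_A,\qquad\zeta=J*\xi_A,\qquad\rho=\Psi(\cdot/N)-\psi=\big((\chi(\cdot/N)-\chi)S\big)*\xi_A .
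\]
Wick powers of $\psi$ are taken with respect to its own variance. We write $\bar Y$ for the spatial mean of $Y$, and let $D^{-1}$ act on $Y-\bar Y$.

Set $\Pi_0=0$. For $j\ge1$, let $\Pi_j$ be a Fourier multiplier with a radial symbol in $C_c^\infty(\R^3\setminus\{0\};[0,1])$ that equals $1$ on $\{2^{-j}\le|\eta|\le2^j\}$. Put
\[
\Xi_j=\cQ\big(D^{-1}(1-\Pi_j^2)\psi\big)+\cQ\big(D^{-1}(1-\Pi_j^2)\zeta\big).
\]
Let $Y_1=\Xi_0,Y_2,\dots$ enumerate the following stationary fields: all the $\Xi_j$, and all finite products of translates, by vectors in $\mathbb Q^4$, of the fields $\Pi_j\psi$, $\Pi_j\zeta$, $\dt\Pi_j\psi$, $\dt\Pi_j\zeta$.

\begin{lemma}\label{LEM:sto}
There are positive integers $i_A\to\infty$ and events $\Omega_A$, with $\PP(\Omega_A^c)\les_qA^{-q}$ for every $q$, on which the following hold.

\textup{(i)} For $t\in[0,N]$, $1\le j\le p$, and $Y\in\{\psi,\zeta,\wick{\psi^2}\}$,
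\[
\|\wick{\psi^j}\|_{\cC^{-\dl}}+\|\zeta\|_{L^\infty}+\|\rho\|_{\cC^{2\dl}}+\|D^{-1}Y\|_{\cC^{3/4}}+N^{3/2}|\bar Y|\le A^\dl .
\]

\textup{(ii)} For $i\le i_A$ and each cube $Q$ of the grid $A\Z^4$ that meets $[0,N]\times\R^3$,
\[
\Big|\fint_QY_i-\E Y_i\Big|\le A^{-1/4}.
\]

Moreover, as $A\to\infty$, each $\E Y_i$ converges to the corresponding expectation for white noise on $\R\times\R^3$, and $\lim_{j}\lim_A\E\,\Xi_j=0$.
\end{lemma}

\begin{proof}
Write the spatial covariance of a field as $N^{-3}\sum_{\eta\in\frac{2\pi}N\Z^3}s(\eta)e^{i\eta\cdot x}$. For $\psi$, we have $s(\eta)=\int\chi^2|S(t,\eta)|^2dt\les(1+|\eta|)^{-3}$. By convolution, $s(\eta)\les_\kappa(1+|\eta|)^{-3+\kappa}$ for $\wick{\psi^j}$ and any $\kappa>0$. For $\zeta$, the function $s$ is bounded and decays exponentially. These bounds are uniform in $N$, and time increments of length $h$ gain $|h|^\kappa$ at the cost of $(1+|\eta|)^\kappa$. Also, $N^{-3}\sum_{0<|\eta|\le1}|\eta|^{-2}\les1$, which controls $D^{-1}$ at low frequencies. Finally,
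\begin{equation}\label{log}
\int_{1/2}^NN^{-3}\sum_\eta|S(t,\eta)|^2dt\les\int_{1/2}^N\frac{dt}t\les\log A,
\end{equation}
and in the same way all derivatives of $\rho$ have variance $O(\log A)$.

The Wiener chaos estimate and Kolmogorov's criterion, used as in \cite[Proposition 2.1]{GKO}, now bound the $q$th moment of the supremum in time of each term in (i) by $C_qN^4(\log A)^q$, for large $q$. The factor $N^4$ is the space-time volume. Chebyshev's inequality gives (i).

Each $Y_i$ lies in a fixed finite sum of Wiener chaoses, has bounded variance, and has a finite range of dependence in time. Hence $\fint_QY_i$ has variance $O_i(A^{-1})$. By the Wiener chaos estimate and a union bound over the cubes in one period, (ii) fails for a given $i$ with probability $O_{i,q}(A^{-q})$. We let $i_A$ grow sufficiently slowly. The last assertions follow from the convergence of Riemann sums and the integrability of $|\eta|^{-1}(1+|\eta|)^{-3}$.
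\end{proof}

\subsection{On the linearized oscillator}

The next lemma is the source of the damping in Theorem \ref{THM:CDI}. In its statement and proof, a bar denotes the mean over a time period.

\begin{lemma}\label{LEM:osc}
Let $p\ge7$ and $k>0$. Let $a''+a^p=0$ with energy $h=\frac12a'^2+\frac1{p+1}a^{p+1}>0$, and put $m=pa^{p-1}$.

\textup{(i)} Solutions of $y''+ky'+(k^2+m)y=0$ satisfy $|(y,y')(t)|\le Ce^{-c(t-t')}|(y,y')(t')|$ for $t\ge t'$, with $C,c>0$ locally uniform in $(k,h)\in(0,\infty)^2$.

\textup{(ii)} Let $y$ solve the same equation forced by a white noise in time, starting from $t=-\infty$. Then $\lambda(k,h):=\frac12\overline{m'\,\E y^2}$ is continuous and strictly positive.
\end{lemma}

\begin{proof}
(i) By scaling, assume $\max|a|=1$, so that $a'^2=\frac2{p+1}(1-a^{p+1})$. The function $Y=e^{kt/2}y$ solves $Y''+(\kappa+m)Y=0$ with $\kappa=\frac34k^2$. We show that its exponential growth rate is less than $k/2=\sqrt{\kappa/3}$.

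Suppose first that $\kappa\ge\frac{p-1}8$. The quantity $\mathcal E=Y'^2+(\kappa+m)Y^2$ satisfies $\mathcal E'\le\frac{(m')_+}{\kappa+m}\mathcal E$. Over a period of $m$, it grows at most by the factor $1+p/\kappa<11$. This period is at least $2/\max|a'|\ge4$. So the growth rate of $Y$ is at most $\frac18\log11<\frac12\le\sqrt{\kappa/3}$.

Suppose now that $\kappa\le\frac{p-1}8$. Put $b=\frac2{p-1}$ and
\[
Y_1=a'Y'-a''Y,\qquad Y_2=baY'-(b+1)a'Y .
\]
This change of variables has determinant $b$, and
\[
Y_1'=-\kappa a'Y,\qquad Y_2'=-Y_1-b\kappa aY,\qquad Y=aY_1-b^{-1}a'Y_2 .
\]
Let $\tilde Y_2=\sqrt{\kappa/2}\,Y_2$, $\mathcal E=Y_1^2+\tilde Y_2^2$, $\alpha=a'/\sqrt b$, and $\beta=a\sqrt{b\kappa/2}$. Then
\[
\tfrac12\mathcal E'=\sqrt{\kappa/2}\,\Big(-2\alpha\beta(Y_1^2-\tilde Y_2^2)+2Y_1\tilde Y_2\big(\alpha^2-\beta^2-\tfrac12\big)\Big).
\]
Since $\alpha^2\le1$ and $\beta^2\le\frac18$,
\[
4\alpha^2\beta^2+(\alpha^2-\beta^2-\tfrac12)^2=(\alpha^2-\tfrac12)^2+\beta^2(2\alpha^2+1)+\beta^4\le\tfrac{41}{64}.
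\]
By the Cauchy-Schwarz inequality, the growth rate is at most $\sqrt{41\kappa/128}<\sqrt{\kappa/3}$.

(ii) By (i), the covariance matrix $\Sigma$ of $(y,y')$ is finite, periodic, and continuous in the parameters. With $\varpi=k^2+m$, It\^o's formula gives
\[
\Sigma_{11}'=2\Sigma_{12},\qquad\Sigma_{12}'=\Sigma_{22}-k\Sigma_{12}-\varpi\Sigma_{11},\qquad\Sigma_{22}'=1-2k\Sigma_{22}-2\varpi\Sigma_{12}.
\]
Averaging $(\Sigma_{22}+\varpi\Sigma_{11})'$ shows that $\lambda=k\overline{\Sigma_{22}}-\frac12$. Next, $(\det\Sigma)'=-2k\det\Sigma+\Sigma_{11}$. Hence $\det\Sigma>0$, and averaging $(\log\det\Sigma)'$ gives $\overline{\Sigma_{11}/\det\Sigma}=2k$. By Jensen's inequality,
\[
\overline{\Sigma_{22}}\ge\overline{\det\Sigma/\Sigma_{11}}\ge\frac1{2k}.
\]
Equality would force $\Sigma_{12}\equiv0$ and $\Sigma_{22}$ to be constant. The first two equations would then make $\Sigma_{11}$ and $\varpi$ constant, which is impossible for $h>0$.
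\end{proof}

\section{Local well-posedness of SvNLW}

The estimates in the proof of Lemma \ref{LEM:sto} also apply with $N=1$. They show that, almost surely, $\wick{\Psi^j}$ and $J*\xi$ belong to $C(\R;\cC^{-\dl})$ and $(\Psi,\dt\Psi)$ belongs to $C(\R;\cX)$. The truncated objects converge in probability in these spaces. We call this collection the enhanced noise.

\begin{proposition}\label{PROP:LWP}
For every realization of the enhanced noise and every $(u_0,u_1)\in\cX$, there is a unique maximal solution $v$ of \eqref{veq}, on an interval $[0,T^*)$, in the class of Theorem \ref{THM:GWP}. It depends continuously on the data and on the enhanced noise. If $T^*<\infty$, then $\|v(t)\|_{\cC^{2\dl}}$ is unbounded as $t\uparrow T^*$.
\end{proposition}

\begin{proof}
Let $(v_0,v_1)=(u_0,u_1)-(\Psi,\dt\Psi)(0)$. We solve
\[
v(t)=(\dt S+DS)(t)v_0+S(t)v_1-\int_0^tS(t-t')\cN(v)(t')\,dt'
\]
in the norm $\sup_{0<t\le T}t^{3\dl}\|v(t)\|_{\cC^{2\dl}}$. The linear part is bounded by \eqref{Sch}. The polynomial map $\cN:\cC^{2\dl}\to\cC^{-\dl}$ has degree $p$, and $t^{-3p\dl}=t^{-3/10}$ is integrable. By \eqref{Sch}, the right-hand side is a contraction on a ball, for a time $T$ depending only on the size of the data and of the enhanced noise.

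The same estimates give $(v,\dt v)\in C([0,T];\cX)$, uniqueness, and continuous dependence. If $\|v\|_{\cC^{2\dl}}$ is bounded near $T^*<\infty$, then the formula above bounds $(v,\dt v)$ in $\cX$, and the solution can be continued.
\end{proof}

Thus Theorem \ref{THM:GWP} reduces to showing that, almost surely, $T^*=\infty$ for all data.

\section{Global well-posedness of SvNLW}

\subsection{The rescaled equation}

Let $v$ solve \eqref{veq} on a subinterval of $[0,1]$, and define
\begin{equation}\label{defV}
V=\eps v(\cdot/N)+\eps\rho,\qquad\text{so that}\qquad\eps u(\cdot/N)=V+\eps\psi .
\end{equation}
By \eqref{log}, the variances of the truncations of $\Psi(\cdot/N)$ and $\psi$ differ in the limit by a constant $c_A=O(\log A)$. The addition formula for Hermite polynomials gives
\[
LV+N^{-2}(V+\eps\psi)+\sum_{j=0}^p\binom pj\eps^jH_{p-j}(V;\eps^2c_A)\wick{\psi^j}=\eps\zeta .
\]

Fix $K\geq1$. We call $V$ \emph{admissible} at level $A$ on $I=[t_-,t_+]\subset[0,N]$ if the noise belongs to $\Omega_A$, $V$ solves this equation on $I$, and $\sup_I\|V\|_{\cC^{2\dl}}\le K$. Implicit constants may now depend on $K$. Since $N^{-2}\le\eps^2$, Lemma \ref{LEM:sto}\,(i) shows that an admissible $V$ satisfies
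\begin{equation}\label{Veq}
LV+V^p=\eps F_1+\eps^2F_2-\eps^2\Theta'(V).
\end{equation}
Here $\Theta$ is a polynomial of degree at most $p-1$ with coefficients $O(\log A)$, and
\[
F_1=\zeta-pV^{p-1}\psi,\qquad \Big\|F_2+\binom p2V^{p-2}\wick{\psi^2}\Big\|_{\cC^{-\dl}}\les\eps^{1/2}.
\]
In particular, $\|LV\|_{\cC^{-\dl}}\les1$. By \eqref{param} and \eqref{Sch},
\begin{equation}\label{interior}
\|V\|_{\cC^{7/4}}+\|\dt V\|_{\cC^{3/4}}+\|\dt^2V\|_{\cC^{-1/4}}\les1\qquad\text{on }I':=[t_-+1,t_+].
\end{equation}
So $V$, $\dt V$, $\nabla V$, and $DV$ are bounded and equicontinuous on $I'\times\R^3$. This regularity also justifies the identities below, by mollification in $x$. All times considered from now on lie in $I'$.

Let $\Phi(V)=\frac1{p+1}V^{p+1}$, and define
\begin{gather*}
w=\dt V+\tfrac12DV,\qquad e=\tfrac12w^2+\tfrac38|\nabla V|^2+\Phi(V),\\
\cD=\tfrac12\cQ(w)+\tfrac38\cQ(\nabla V)+\frac1{2\pi^2}\int\frac{d_y\Phi(V)-V^pd_yV}{|y|^4}\,dy .
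\end{gather*}
The last numerator is comparable to $(|V|+|V(\cdot+y)|)^{p-1}|d_yV|^2$. We have $(\dt+\frac12D)V=w$ and $(\dt+\frac12D)w=LV+\frac34\Delta V$. Together with \eqref{carre}, this gives the basic identity
\begin{equation}\label{energy}
(\dt+\tfrac12D)e+\cD=\tfrac34\operatorname{div}(w\nabla V)+w(LV+V^p).
\end{equation}

The function $\cD$ is bounded, and
\begin{equation}\label{QV}
\cQ(V^{p-1})+\cQ(V^p)\les\cD,\qquad\cQ(V)\les\cD^{1/p}.
\end{equation}
The first bound holds because $2(p-2)\ge p-1$. For the second, we use the Lipschitz bound when $|y|\le r$ and H\"older's inequality when $|y|>r$. This gives $\cQ(V)\les r+r^{-\frac{p-1}{p+1}}\cD^{\frac2{p+1}}$, and we optimize in $r$.

To estimate the forcing, put $F_1^{(j)}=(1-\Pi_j^2)\zeta-pV^{p-1}(1-\Pi_j^2)\psi$, so that $F_1^{(0)}=F_1$.

\begin{lemma}\label{LEM:force}
Fix a time. Let $s\ge1$ and $\phi\ge0$ satisfy $\|\phi\|_{L^1}+s\|\nabla\phi\|_{L^1}\les1$, and let $\|g\|_{\cC^{3/4}}\les1$. Then, with $C$ independent of $j$,
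\begin{align*}
\Big|\int\phi gF_1^{(j)}\Big|&\le C\int\phi\,(\cQ(g)+\cD)^{\frac12}\,\Xi_j^{\frac12}+C_jA^\dl\Big(\frac{\log2s}s+\eps^{\frac32}\Big),\\
\Big|\int\phi gF_2\Big|&\les A^\dl\int\phi\,(\cQ(g)+\cD)^{\frac1{2p}}+A^\dl\,\frac{\log2s}s+\eps^{\frac12}.
\end{align*}
\end{lemma}

\begin{proof}
Write $Y=\bar Y+D(D^{-1}Y)$ and use \eqref{carre}, together with $d_y(\phi f)=\phi\,d_yf+f(\cdot+y)\,d_y\phi$ and $\|d_y\phi\|_{L^1}\les\min(|y|/s,1)$. We obtain
\[
\Big|\int\phi fY\Big|\le\int\phi\,\cQ(f)^{\frac12}\cQ(D^{-1}Y)^{\frac12}+C\|f\|_{L^\infty}\Big(\frac{\log2s}s\|D^{-1}Y\|_{\cC^{3/4}}+|\bar Y|\Big).
\]
Apply this with $f=g$, $gV^{p-1}$, and $gV^{p-2}$, and use \eqref{QV} and Lemma \ref{LEM:sto}\,(i). The remaining part of $F_2$ is estimated by \eqref{dual}.
\end{proof}

For $f\geq0$, we write
\[
[f]_R(t)=\sup_x\fint_{t-R}^t\fint_{B(x,R)}f .
\]

\begin{lemma}\label{LEM:loc}
Let $V$ be admissible, $1\le r\le R\le2N$, and $t_s=t+r-s$. If $[t_R,t]\subset I'$, then at every point $x$,
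\begin{equation}\label{loc}
\begin{split}
P(r)e(t)+\frac12\int_r^RP(s)\cD(t_s)\,ds\le{}&P(R)e(t_R)+C\int_r^RP(s)\big(|w||\nabla V|\big)(t_s)\frac{ds}s\\
&+C(\eps^2R+\eps^{1/2}).
\end{split}
\end{equation}
Consequently, if $R\geq1$ and $[t-R,t]\subset I'$, then
\begin{equation}\label{diss}
[\cD+\cQ(\dt V)]_R\les R^{-1}+\eps^2,\qquad[|\nabla V|^2]_R\les[\cD]_R^{2/3}[V^2]_R^{1/3}.
\end{equation}
\end{lemma}

\begin{proof}
Apply $P(s)$ to \eqref{energy} at time $t_s$ and integrate in $s$. It remains to estimate the right-hand side of \eqref{Veq} multiplied by $w$. By Lemma \ref{LEM:force} and Young's inequality, the terms $F_1$ and $F_2$ contribute at most
\[
\frac14\int_r^RP(s)\cD\,ds+C\eps^2\int_r^RP(s)\Xi_0\,ds+C(\eps^2R+\eps^{1/2}).
\]
Here we used $\dl\le1/p$. For $s\le A$ we have $\Xi_0\les A^{2\dl}$. For $s\ge A$, the kernel $P_s(x)$ is comparable to a constant on each cube of side $A$ in $(s,x)$, so Lemma \ref{LEM:sto}\,(ii) applies. Hence $\int_r^RP(s)\Xi_0\,ds\les R+A^{1+2\dl}$, which is acceptable. Finally,
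\[
w\Theta'(V)=(\dt+\tfrac12D)\Theta(V)+O(\log A)\cQ(V).
\]
After multiplication by $\eps^2$, the first term gives boundary terms of size $\eps^2\log A$. The second is at most $\frac14\cD+C\eps^2$, by \eqref{QV}. This proves \eqref{loc}.

Taking $(R,2R)$ in place of $(r,R)$ gives the bound on $[\cD]_R$. Applying \eqref{Riesz} to $d_yV$ and integrating in $t$ and $y$ gives $[\cQ(DV)]_R\les[\cQ(\nabla V)]_R+R^{-2}$. This yields the bound on $[\cQ(\dt V)]_R$. Lastly, let $\varphi_\ell$ be a mollifier at scale $\ell$. Since $|\nabla V-\varphi_\ell*\nabla V|^2\les\ell\,\cQ(\nabla V)$, we have $[|\nabla V|^2]_R\les\ell[\cD]_R+\ell^{-2}[V^2]_R$ for every $\ell>0$. We optimize in $\ell$.
\end{proof}

\subsection{From averages to pointwise bounds}

We begin with the deterministic Liouville theorem.

\begin{proposition}\label{PROP:Liou}
Let $V$ be a bounded solution of $LV+V^p=0$ on $(-\infty,0]\times\R^3$. Suppose that, for some $b>0$,
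\begin{equation}\label{decay}
\sup_{t,x}P(r)e(t,x)\les r^{-b}\qquad\text{for all }r\ge1.
\end{equation}
Then $V=0$.
\end{proposition}

\begin{proof}
By \eqref{param} and \eqref{Sch}, $V$ is smooth with bounded derivatives. Inequality \eqref{loc} holds with $\eps=0$ for all $1\le r\le R$. Hence \eqref{decay} gives
\[
[e]_R\les R^{-b},\qquad[\cD]_R\les R^{-b-1},\qquad[V^2]_R\les R^{-\frac{2b}{p+1}},
\]
uniformly in $t$. By the second estimate in \eqref{diss},
\[
[|w||\nabla V|]_R\les R^{-b'},\qquad b'=\frac b2+\frac{b+1}3+\frac b{3(p+1)}.
\]
Let $R\to\infty$ in \eqref{loc} and sum over dyadic ranges of $s$. We obtain \eqref{decay} with $b'$ in place of $b$. The map $b\mapsto b'$ is a contraction with fixed point $\frac{2(p+1)}{p-1}>2$. After finitely many steps, we may therefore assume that $b>2$.

Now put $Z=\dt V+e^{i\pi/3}DV$, $g=|V|^{(p+1)/2}$, and $\tilde e=\frac12|Z|^2+\frac1{p+1}g^2$. By \eqref{decay} and \eqref{Riesz},
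\[
\alpha(R):=\sup_{t,x}\fint_{B(x,R)}\tilde e\les R^{-b}+R^{-2-\frac{2b}{p+1}}=o(R^{-2}).
\]
We have $\dt Z+e^{-i\pi/3}DZ=-V^p$ and $\operatorname{Re}Z=\dt V+\frac12DV$. By the convexity of $|\cdot|^{(p+1)/2}$, we also have $V^pDV\ge\frac2{p+1}gDg$ pointwise. Hence
\[
\dt\tilde e\le-\operatorname{Re}\big(e^{-i\pi/3}\bar ZDZ\big)-\tfrac1{p+1}gDg .
\]
Integrate this against $\chi_R^2/|x|$ and write $\chi_RD=D\chi_R-[D,\chi_R]$. We apply Lemma \ref{LEM:Hardy} to $\chi_RZ$ and $\chi_Rg$, and we treat the commutators by \eqref{comm} and Young's inequality. For $M_R(t)=\int\chi_R^2\tilde e\,|x|^{-1}dx$, this gives
\[
M_R'+c\int\frac{\chi_R^2\tilde e}{|x|^2}\,dx\le CR\,\alpha(R).
\]
The integral is at least $M_R/R$, and $M_R$ is bounded on $(-\infty,0]$. Thus $M_R(t)\les R^2\alpha(R)$ for all $t$. Letting $R\to\infty$ gives $\tilde e=0$.
\end{proof}

In the next two propositions, $V_n$ is admissible at level $A_n\to\infty$ on an interval $[t_n-T_n,t_n]$, with $K$ fixed. The realization of the noise may depend on $n$.

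\begin{proposition}\label{PROP:point}
Suppose that $R_n\to\infty$, $R_n\le\min(A_n^2,T_n/2)$, and $[e_n]_{R_n}(t_n)\to0$. Then $\|V_n(t_n)\|_{\cC^{2\dl}}\to0$.
\end{proposition}

\begin{proof}
Multiplying $R_n$ by a sequence that tends to zero sufficiently slowly, we may also assume $\eps_n^2R_n\to0$. Let $x_n$ be arbitrary. By \eqref{Veq} and \eqref{interior}, a subsequence of $V_n(t_n+\cdot,x_n+\cdot)$ converges in $C^1_{\rm loc}$ to a bounded solution $V$ of $LV+V^p=0$ on $(-\infty,0]\times\R^3$. The functions $DV_n$ converge as well, by \eqref{interior} and dominated convergence.

By \eqref{diss}, $[|\nabla V_n|]_s\les s^{-1/3}$ for $1\le s\le R_n$. So the integral on the right-hand side of \eqref{loc} is $O(r^{-1/3})$. Fix $t\le0$ and $r\ge1$. Apply \eqref{loc} at time $t_n+t$ and average over $R\in[R_n/4,R_n/2]$. For large $n$, we get
\[
P(r)e_n(t_n+t)\les[e_n]_{R_n}(t_n)+r^{-1/3}+\eps_n^2R_n+\eps_n^{1/2}.
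\]
Thus $V$ satisfies \eqref{decay} with $b=\frac13$, and $V=0$ by Proposition \ref{PROP:Liou}. Since $x_n$ was arbitrary, $\|V_n(t_n)\|_{L^\infty}\to0$. We conclude by interpolation with \eqref{interior}.
\end{proof}

We measure the size of $v$ by the continuous function
\[
\cA(t)=\max\Big(1,\ \|v(t)\|_{L^\infty},\ \|v(t)\|_{\dot C^{2\dl}}^{1/(1+(p-1)\dl)}\Big).
\]
The exponent matches the scaling \eqref{defV}. Fix $K$ large. On $\Omega_A$, with $A$ large,
\begin{equation}\label{size}
\cA(t)\le4A\ \Longrightarrow\ \|V(Nt)\|_{\cC^{2\dl}}\le K,\qquad\cA(t)\ge A\ \Longrightarrow\ \|V(Nt)\|_{\cC^{2\dl}}\gtrsim1 .
\end{equation}
By the Borel-Cantelli lemma, almost surely $\Omega_A$ occurs for all large $A$. The same holds simultaneously for all integer time shifts of the noise.

\subsection{Case $p=3,5$}

Work on the event just described, and suppose that $T^*<\infty$ for some data. After an integer time shift, $v$ is a solution on $(0,T^*)$ with $T^*\le1$. Choose $\tau_n\uparrow T^*$ with
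\[
\cA(\tau_n)=n=\max_{[T^*/2,\tau_n]}\cA .
\]
Take $A_n=n$ and $t_n=N_n\tau_n$. By \eqref{size}, $V_n$ is admissible on $[N_nT^*/2,t_n]$. Since $p\le5$, the number $R_n=N_nT^*/8$ is at most $A_n^2$.

For each $\kappa>0$, the function $v$ is bounded on $[T^*/2,T^*-\kappa]$. So $V_n\to0$ uniformly on the rescaled interval. By \eqref{interior}, the same is true of $e_n$, away from the left endpoint. Since $e_n$ is bounded and $\kappa$ is arbitrary, $[e_n]_{R_n}(t_n)\to0$. Proposition \ref{PROP:point} now contradicts \eqref{size}. This proves Theorem \ref{THM:GWP} for $p=3,5$.

\subsection{Case $p\ge7$}

Now $N\gg A^2$, and the noise cannot be neglected over times of order $N$. The following proposition shows that it acts in our favor.

\begin{proposition}\label{PROP:damp}
Let $p\ge7$ and $T_n/A_n^2\to\infty$. Then $[e_n]_{A_n^2}(t_n)\to0$.
\end{proposition}

We first use it to complete the proofs of the main results.

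\begin{proof}[Proof of Theorems \ref{THM:GWP} and \ref{THM:CDI} for $p\ge7$]
We claim that there is a deterministic $C_0$ with the following property. Suppose that $A=\lfloor\cA(t)\rfloor\ge C_0$, that $\Omega_A$ occurs, and that $v$ is a solution on
\[
[t-C_0A^{-\frac{p-5}2},t]\subset(0,1].
\]
Then $\cA(t')>2\cA(t)$ for some $t'$ in this interval.

Otherwise, take a counterexample for each $C_0=n$. By \eqref{size}, we obtain admissible $V_n$ with $T_n=nA_n^2$ and $\|V_n(t_n)\|_{\cC^{2\dl}}\gtrsim1$. This contradicts Propositions \ref{PROP:damp} and \ref{PROP:point}, and the claim follows.

Let $A_*$ be the least integer $\geq C_0$ such that $\Omega_A$ occurs for all $A\ge A_*$. By Lemma \ref{LEM:sto}, all moments of $A_*$ are finite. Let $v$ be any solution on $(0,t]$ with $t\le1$. Suppose that
\[
\cA(t)\ge A_*\qquad\text{and}\qquad t>C_0\sum_{j\ge0}\big(2^{j-1}\cA(t)\big)^{-\frac{p-5}2}.
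\]
Iterating the claim gives a sequence of times in a compact subset of $(0,t]$ along which $\cA\to\infty$. This is impossible. Hence
\begin{equation}\label{final}
\cA(t)\le A_*+Ct^{-\frac2{p-5}}.
\end{equation}
Applying \eqref{final} to all integer time shifts of the noise shows that $T^*=\infty$ for all data. Applying it to the shift by $t_0$ gives \eqref{CDI}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{PROP:damp}]
We drop the index $n$ and pass to subsequences freely. Choose arbitrary centers $x_n$, and translate $(t_n,x_n)$ to the origin. Let $\mathsf e\ge0$ be a weak-$*$ limit of $e(A^2z)$ in $L^\infty((-\infty,0)\times\R^3)$. It suffices to prove that $\mathsf e=0$.

Fix $\theta=\vartheta^2$, where $\vartheta\in C_c^\infty((-\infty,0)\times\R^3)$ and $\int\theta=1$. Write
\[
\av f=\int\theta(z)f(A^2z)\,dz,\qquad\cG=\cD+\cQ(\dt V).
\]
By \eqref{diss}, \eqref{QV}, and \eqref{Riesz},
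\begin{equation}\label{small}
\av\cG\les\eps^2,\qquad\av{|\nabla V|^2+|DV|^2+\cQ(V)}\to0 .
\end{equation}
These bounds are uniform under all translations of the fields in space and bounded translations in time. Also, $\theta(\cdot/A^2)$ varies by $O(\eps)$ on cubes of side $A$. So Lemma \ref{LEM:sto}\,(ii), applied to $Y_i$ and, if $Y_i$ is a product, to $Y_i^2$, gives
\begin{equation}\label{LLN}
\av{Y_i}-\E Y_i\to0\qquad\text{for every }i.
\end{equation}

\smallskip\noindent
\emph{Step 1: the energy balance.} Average the identity
\[
(\dt+\tfrac12D)(Vw)=w^2+V\,LV+\tfrac34V\Delta V-\cQ(V,w).
\]
By \eqref{Veq} and \eqref{small}, we get $\av{w^2-V^{p+1}}\to0$. Since $\theta$ is arbitrary, $\frac12(\dt V)^2(A^2z)$ converges weakly-$*$ to $\nu\mathsf e$, where $\nu=\frac{p+1}{p+3}$.

Next, multiply \eqref{Veq} by $\dt V$:
\begin{align*}
\dt\Big(\tfrac12(\dt V)^2+\tfrac12|\nabla V|^2+\Phi(V)+\eps^2\Theta(V)\Big)&+\tfrac12D\big((\dt V)^2\big)-\operatorname{div}(\dt V\,\nabla V)\\
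&=-\cQ(\dt V)+\eps F_1\dt V+\eps^2F_2\dt V .
\end{align*}
We average and multiply by $\eps^{-2}=A^2$. The divergence term tends to zero by \eqref{small}. By Lemma \ref{LEM:force}, $|\av{F_2\dt V}|\les A^\dl\eps^{1/p}\to0$. Therefore,
\begin{equation}\label{balance}
\int\mathsf e\,(-\dt+\nu D)\theta\,dz=-\mathcal I,\qquad\mathcal I:=\lim\big\langle\eps^{-2}\cQ(\dt V)-\eps^{-1}F_1\dt V\big\rangle .
\end{equation}
We will show that for each $h_0>0$ there is $c_0>0$, independent of $\theta$, such that
\begin{equation}\label{goal}
\mathcal I\ge c_0\int\theta\,(\mathsf e-h_0)\,dz .
\end{equation}
This suffices. Indeed, by \eqref{balance} and \eqref{goal}, a mollification $f$ of $\mathsf e-h_0$, with a kernel of the form $\vartheta^2$, is smooth and bounded and satisfies $(\dt+\nu D+c_0)f\le0$. Thus
\[
f(t)\le e^{-c_0s}e^{-\nu sD}f(t-s)\longrightarrow0\qquad\text{as }s\to\infty .
\]
So $\mathsf e\le h_0$ for every $h_0>0$.

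\smallskip\noindent
\emph{Step 2: linearization.} Fix $j\ge1$ and put
\[
\Pi=\Pi_j,\qquad W=\eps^{-1}\Pi V,\qquad m=pV^{p-1}.
\]
The kernel of $\Pi$ is a Schwartz function with integral zero. Since the symbol vanishes near the origin, $\Pi V$ is also the convolution of $\nabla V$ with such a kernel. Hence
\begin{equation}\label{Wbd}
|W|+|\dt W|+\eps^{-1}|\Pi(V^p)|\les\eps^{-1}\cG^{1/2},
\end{equation}
and the same bound holds for all spatial derivatives of these functions.

Let $\mathsf v_y=|V|+|V(\cdot+y)|$ and $\mathsf r_y=|d_y\dt V|+\mathsf v_y^{(p-1)/2}|d_yV|$. Then $\mathsf r_y$ is bounded and $\int\mathsf r_y^2|y|^{-4}dy\les\cG$. Expand $d_y(V^p)$ and $d_y(m\,\dt V)$ to first order in $(d_yV,d_y\dt V)$. Since $|d_yV|\le\mathsf v_y$ and $p\ge7$, the remainders are bounded by a multiple of
\[
\mathsf r_y^2+\mathsf v_y^{p-3}|d_yV|^2\les\mathsf r_y^{\frac{2(p-1)}{p+1}}\les\mathsf r_y^{3/2}.
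\]
Integrating against the kernel of $\Pi$, we find
\begin{equation}\label{Taylor}
|\eps^{-1}\Pi(V^p)-mW|+|\eps^{-1}\Pi(m\,\dt V)-\dt(mW)|\les\eps^{-1}\cG^{3/4}.
\end{equation}
By \eqref{small}, the right-hand side has average $O(\eps^{1/2})$. Moreover, \eqref{dual} and \eqref{QV} give $|\Pi(m\psi)-m\Pi\psi|\les A^\dl\cG^{1/4}$, which tends to zero in mean square. Applying $\eps^{-1}\Pi$ to \eqref{Veq}, we obtain
\begin{equation}\label{Weq}
\big\langle|LW+mW-\Pi\zeta+m\Pi\psi|\big\rangle\to0 .
\end{equation}
The same equation, together with \eqref{Wbd} and \eqref{LLN}, shows that $\av{|\dt^2W|^2}\les1$.

We now rewrite $\mathcal I$. By Lemma \ref{LEM:force} and \eqref{LLN},
\[
\limsup\eps^{-1}|\av{F_1^{(j)}\dt V}|\le C_\theta\lim_A(\E\,\Xi_j)^{1/2}=:\kappa_j,\qquad\lim_{j\to\infty}\kappa_j=0 .
\]
The rest of $F_1$ is $\Pi^2\zeta-m\Pi^2\psi$. We move one factor $\Pi$ onto $\dt V$ and $m\,\dt V$, respectively. After multiplication by $\eps^{-1}$, the commutator with the weight costs $O(\eps^{-1}A^{-2}A^\dl)$. By \eqref{Taylor} and $|\Pi\psi|\les A^\dl$,
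\[
\eps^{-1}\av{(F_1-F_1^{(j)})\dt V}=\av{\dt W\,\Pi\zeta-\dt(mW)\,\Pi\psi}+o(1).
\]
Since $\|\Pi\|_{L^2\to L^2}\le1$, commuting $\Pi$ with $\vartheta(\cdot/A^2)$ also gives, for each fixed $y$,
\[
\av{|d_y\dt W|^2}^{1/2}\le\eps^{-1}\av{|d_y\dt V|^2}^{1/2}+O(\eps).
\]
By Fatou's lemma, we conclude that
\begin{equation}\label{Ilow}
\mathcal I\ge\int\liminf\av{|d_y\dt W|^2}\frac{dy}{2\pi^2|y|^4}+\liminf\av{\dt(mW)\,\Pi\psi-\dt W\,\Pi\zeta}-\kappa_j .
\end{equation}

\smallskip\noindent
\emph{Step 3: a stationary limit.} The noise is fixed, and we introduce a new source of randomness. Choose a point $z_*$ with density $A^{-8}\theta(z/A^2)$, and consider the shifted fields
\[
(V,W,\Pi\psi,\Pi\zeta)(z_*+\cdot).
\]
Their time intervals exhaust $\R$. By \eqref{interior}, \eqref{LLN}, the bounds of Step 2, and Sobolev's embedding, their laws are tight for locally uniform convergence of $V,\dt V,W,\dt W,\Pi\psi,\Pi\zeta$. Denote a limit in law by $(a,\tilde W,\tilde\psi,\tilde\zeta)$, and expectation for this limit by $\mathbf E$. Second moments are bounded uniformly in $x$, so convolutions with Schwartz functions pass to the limit. On these frequency-localized fields, $D$ and $\Delta$ are such convolutions.

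The limit has the following properties.
\begin{itemize}
\item It is stationary in space-time, since the density of $z_*$ is asymptotically invariant under fixed translations.
\item By \eqref{small} and \eqref{Veq}, $a=a(t)$ is independent of $x$ and solves $a''+a^p=0$. Its energy $h$ is bounded by a constant $h_1$ depending only on $K$ and $p$, and $\mathbf Eh=\int\theta\,\mathsf e$.
\item By \eqref{LLN} and the method of moments, $(\tilde\psi,\tilde\zeta)$ has the law of $(\Pi G*\tilde\xi,\Pi J*\tilde\xi)$, where $\tilde\xi$ is a white noise on $\R\times\R^3$.
\item The function $a$ is independent of $(\tilde\psi,\tilde\zeta)$. Indeed, $a$ is invariant under spatial translations, while the Gaussian field is ergodic under them, because its spatial spectral measure has a density.
\item With $\tilde m=pa^{p-1}$, \eqref{Weq} gives
\begin{equation}\label{limeq}
L\tilde W+\tilde m\tilde W=\tilde\zeta-\tilde m\tilde\psi .
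\end{equation}
\end{itemize}
The products in \eqref{Ilow} are uniformly integrable, because $W,\dt W$ are bounded in $L^2$ and $\Pi\psi,\Pi\zeta$ are bounded in $L^4$. For the stationary field, \eqref{carre} gives $\mathbf E\cQ(\dt\tilde W)=\mathbf E[\dt\tilde W\,D\dt\tilde W]$. Hence
\begin{equation}\label{Ilim}
\mathcal I+\kappa_j\ge\mathbf E\big[\dt\tilde W\,D\dt\tilde W+\dt(\tilde m\tilde W)\tilde\psi-\tilde\zeta\,\dt\tilde W\big].
\end{equation}

\smallskip\noindent
\emph{Step 4: the sign.} Multiply \eqref{limeq} by $\dt\tilde W$. By stationarity,
\[
\mathbf E[\dt\tilde W\,D\dt\tilde W]=\mathbf E\big[\tfrac12\tilde m'\tilde W^2+(\tilde\zeta-\tilde m\tilde\psi)\dt\tilde W\big].
\]
By independence, $\mathbf E[\tilde m'\tilde\psi^2]=0$. So the right-hand side of \eqref{Ilim} equals $\frac12\mathbf E[\tilde m'U^2]$, where $U=\tilde W+\tilde\psi$ solves
\[
LU+\tilde mU=L\tilde\psi+\tilde\zeta .
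\]

Condition on $a$, and suppose that $h>0$; the event $h=0$ contributes nothing. The forcing is still distributed as $\Pi\tilde\xi$. The field $U$ is still stationary in space, with frequencies in the support of the symbol $\Pi(\eta)$. Write Duhamel's formula for $U(t)$ starting from a time $t'<t$. By Lemma \ref{LEM:osc}\,(i) and the spectral theorem, the homogeneous part has conditional second moment at most
\[
C(h)e^{-c(h)(t-t')}\,\mathbf E\big[\,U(t',0)^2+\dt U(t',0)^2\,\big|\,a\big].
\]
The last factor has an expectation independent of $t'$. So this bound tends to zero in probability as $t'\to-\infty$. Thus $U$ is the stochastic convolution started from $-\infty$, and its Fourier modes are those of Lemma \ref{LEM:osc}\,(ii) with $k=|\eta|$.

We may average $\tilde m'(t)\mathbf E[U(t,0)^2\,|\,a]$ in time, by the ergodic theorem. With $\lambda(k,0):=0$, this gives
\[
\tfrac12\mathbf E[\tilde m'U^2]=\mathbf E\int\Pi(\eta)^2\lambda(|\eta|,h)\frac{d\eta}{(2\pi)^3}\ge\mathbf E\Lambda(h),\qquad\Lambda(h):=\int_{1\le|\eta|\le2}\lambda(|\eta|,h)\frac{d\eta}{(2\pi)^3}.
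\]
The function $\Lambda$ is nonnegative, and it is continuous and positive on $(0,\infty)$. Hence, for each $h_0>0$, there is $c_0>0$ such that $\Lambda(h)\ge c_0(h-h_0)$ on $[0,h_1]$. This constant does not depend on $j$ or $\theta$. Letting $j\to\infty$ in \eqref{Ilim} proves \eqref{goal}.
\end{proof}

\section{Ergodicity of SvNLW}

\begin{proof}[Proof of Theorem \ref{THM:MIX}]
The solution is a time-homogeneous Markov process on $\cX$. This follows from uniqueness and from its approximation by \eqref{reg}, which shows that it depends only on the data and on the noise after the initial time.

By \eqref{final}, applied with $t_0=\frac12$ and $t_0=1$, the norm $\sup_{1\le t\le2}\|v(t)\|_{\cC^{2\dl}}$ is bounded by a random variable independent of the data. By \eqref{param} and \eqref{Sch}, so is $\|(v,\dt v)(2)\|_\cX$. Thus there is a ball $B\subset\cX$ with $\mathsf P_2(\mathsf x,B)\ge\frac12$ for all $\mathsf x$. We claim that, for some $T,c>0$,
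\begin{equation}\label{Doeblin}
\mathsf P_T(\mathsf x,E)-\mathsf P_T(\mathsf y,E)\le1-c\qquad\text{for all }\mathsf x,\mathsf y\in B\text{ and all Borel sets }E .
\end{equation}
Then $\mathsf P_{2+T}$ contracts the total variation distance by the factor $1-\frac c4$, and the theorem follows from the contraction principle.

Let $\tau$ be the first nonnegative time at which the norm of the enhanced noise reaches a level $M$. Choose $M$ so that $\PP(\tau>1)\ge\frac34$. Let $u=\Psi+v$ be the solution with data $\mathsf x$. Let $\phi_0$ be $\chi(2t/T)$ times the solution of $L\phi=0$ with data $\mathsf y-\mathsf x$. For $T=T(B,M)\le1$ small, the contraction argument of Proposition \ref{PROP:LWP} gives an adapted solution on $[0,T\wedge\tau]$ of
\[
\phi(t)=\phi_0(t)-\int_0^t\chi\Big(\frac{2(t-t')}{T-t'}\Big)S(t-t')\mathcal M(t')\,dt',\qquad\mathcal M=\cN(v+\phi)-\cN(v).
\]
It satisfies the deterministic bound $\|\mathcal M(t')\|_{\cC^{-\dl}}\les(t')^{-3/10}$. The integrand vanishes unless $t'\geq2t-T$. So $(\phi,\dt\phi)(T)=0$ on $\{\tau>T\}$.

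We have $L\phi+\mathcal M=\gamma$, where $\gamma$ collects the terms in which a derivative falls on a cutoff. The term $L\phi_0$ is bounded. The other terms are supported where $t-t'\sim T-t$. By \eqref{Sch}, their kernels map $\cC^{-\dl}$ to $L^\infty$ with norm $O((T-t)^{-1-2\dl})$. Thus $\|\gamma(t)\|_{L^\infty}\les_T(T-t)^{-2\dl}$. Extended by zero outside $[0,T\wedge\tau]$, the process $\gamma$ is adapted and has a deterministic bound in $L^2_{t,x}$.

Up to time $T\wedge\tau$, the function $u+\phi$ is the solution with data $\mathsf y$ and noise $\xi+\gamma$. Here we use that the Wick powers of $\Psi+G*\gamma$ are given by the binomial formula. By Girsanov's theorem and the Cauchy-Schwarz inequality,
\[
\mathsf P_T(\mathsf x,E)\le\tfrac14+C\,\mathsf P_T(\mathsf y,E)^{1/2},
\]
with $C\geq1$ independent of $\mathsf x,\mathsf y\in B$ and $E$. Put $c=(4C)^{-2}$. If $\mathsf P_T(\mathsf y,E)\le c$, then $\mathsf P_T(\mathsf x,E)\le\frac12$. Otherwise \eqref{Doeblin} is immediate. This completes the proof.
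\end{proof}

\end{document}
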